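\documentclass[centertags]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\dist}{dist}

\title[Lipschitz manifolds without a gap condition]{Lipschitz manifolds for the stochastic Navier--Stokes equations without a gap condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60H15; Secondary 37L25, 37L30, 37L55, 35Q30}
\keywords{Random attractors, inertial manifolds, gap condition, bi-Lipschitz embeddings, stochastic Navier--Stokes equations}

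\begin{document}

\begin{abstract}
Global invariant manifolds reduce a stochastic partial differential equation to finitely many degrees of freedom. Their construction rests on a gap condition that fails for the Navier--Stokes equations. We show that much of the resulting geometry is restored by noise. For the Navier--Stokes equations on the two dimensional torus, with any viscosity and an arbitrarily small additive noise acting on all modes, the random attractor almost surely lies on a finite dimensional Lipschitz manifold which attracts bounded sets at any prescribed exponential rate. In particular, the attractor is bi-Lipschitz equivalent to a subset of a Euclidean space. It is also an invariant H\"older graph over finitely many Fourier modes, and this graph is pointwise Lipschitz almost everywhere for every invariant measure.
\end{abstract}

\maketitle

\section{Introduction}

A dissipative partial differential equation is expected to have only finitely many relevant degrees of freedom at large times. Manifolds give this expectation a geometric meaning. If the attractor lies on a finite dimensional Lipschitz manifold, then finitely many coordinates describe it with bounded distortion. This paper is about such manifolds for a \emph{stochastic} equation whose linear part has no sufficiently large spectral gap.

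For deterministic equations, inertial manifolds were constructed under a gap condition by Foias, Sell and Temam \cite{FST}. The condition fails for the Navier--Stokes equations on the two dimensional torus. Their attractor has finite fractal dimension, and therefore has linear embeddings into Euclidean spaces with H\"older continuous inverse \cite{HK}. Whether it has a bi-Lipschitz embedding, or even finite Assouad dimension, is to our knowledge open; see Robinson \cite{Rob} and Zelik \cite{Z}. Parabolicity alone cannot give the answer. Eden, Kalantarov and Zelik \cite{EKZ} found smooth semilinear parabolic equations whose attractors lie on no finite dimensional Lipschitz manifold. In their examples, distinct orbits on the attractor approach each other faster than any exponential.

For stochastic equations, Duan, Lu and Schmalfu{\ss} \cite{DLS} obtained global invariant Lipschitz graphs by a random graph transform; see also \cite{BF,DD,GC}. These results again require a gap, and \cite{DLS} observes that the requirement cannot be removed from the general theory. Without a gap, one has \emph{local} invariant manifolds coming from the multiplicative ergodic theorem \cite{MZZ,LL,GV}, and one knows that random attractors have finite dimension \cite{Deb,LR}. Neither fact places the attractor on a Lipschitz manifold.

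We show here that noise can play the role of the gap. Consider the Navier--Stokes equations on $\mathbb{T}^2$,
\begin{equation}\label{ns}
du=\big(\nu\Delta u+B(u,u)+f\big)\,dt+dW,\qquad W=\sum_{k\in\Z^2\setminus\{0\}}q_kW_ke_k ,
\end{equation}
where $\nu>0$, $f\in H^2$, and $(e_k)$ is the real trigonometric basis. Our only assumption is that
\begin{equation}\label{noise}
\sum_k|k|^8q_k^2<\infty,\qquad q_k\ge c\,|k|^{-\alpha}\quad\text{for some }c,\alpha>0 .
\end{equation}
The noise may thus be arbitrarily weak. We prove the following about the random attractor $\cA(\omega)$.
\begin{itemize}
\item For every $\Gamma>0$ there is an $n$ such that, almost surely, $\cA(\omega)$ lies on a bi-Lipschitz image of $\R^n$ which attracts bounded sets at rate $e^{-\Gamma t}$ (Theorem \ref{main}).
\item $\cA(\omega)$ is a graph over finitely many Fourier modes, with H\"older exponent arbitrarily close to one. The dynamics on it is given by a closed, uniquely solvable system for these modes. The graph is pointwise Lipschitz almost everywhere for every invariant measure (Theorem \ref{graph}).
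\end{itemize}
The manifold in the first statement is not claimed to be invariant. The invariant object is the graph in the second.

The mechanism is that noise moves part of a high frequency difference of two solutions into lower modes, which decay slowly. For solutions of linear equations driven by \eqref{ns}, this effect was used by Hairer, Punshon-Smith, Rosati and Yoo \cite{HPRY}, following Hairer and Rosati \cite{HR}. For recent work on the associated projective processes see \cite{LLL,PR}. We have to control \emph{all} pairs of orbits at once, including pairs selected with knowledge of the future noise. For this we give a self-contained proof of negative moment bounds of every order, and apply them along a net in the manner of \cite{HK}. This excludes the fast approach of orbits seen in \cite{EKZ}.

It then becomes possible to linearize at every point and every scale. We find that each ball of small radius $r$ in the attractor lies within $r^{9/8}$ of a plane of fixed dimension. Finally, we show that any compact subset of a Hilbert space with this property has a bi-Lipschitz embedding in some $\R^n$. The property is a one-sided Reifenberg condition, but, in contrast to David and Toro \cite{DT}, we assume no coherence between the planes. Our construction combines the colouring argument of Assouad \cite{As} with the spirals of Nash \cite{Na}.

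Section \ref{s2} sets up the random dynamical system. The transfer to low modes is proved in Section \ref{s3} and applied to the attractor in Section \ref{s4}. Section \ref{s5} contains the embedding theorem and Section \ref{s6} the main results. Routine energy estimates are left to the Appendix.

\section{Random dynamical systems}\label{s2}

Give $\mathbb{T}^2=\R^2/2\pi\Z^2$ normalized Lebesgue measure. Let $H$ be the space of square integrable, divergence free vector fields of mean zero, with norm $|\cdot|$, and let $H^s\subset H$ have norm $\|u\|_s=|(-\Delta)^{s/2}u|$. We write $P_\ell$ for the projection onto the modes $|k|\le\ell$ and
\[
\|u\|_*=\sum_k|k|\,|\hat u_k|,\qquad\text{so that}\quad |u|_\infty,\ |\nabla u|_\infty\le\|u\|_*\le C\|u\|_3 .
\]
The term $B(u,v)$ is the Leray projection of $-(u\cdot\nabla)v$, and $\cB(u,v)=B(u,v)+B(v,u)$. Passing to $\nu^{-1}u(t/\nu)$ preserves \eqref{noise}, so we take $\nu=1$. Constants are deterministic unless we say otherwise.

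Let $\Omega$ be the space of continuous paths $\omega:\R\to H^4$ with $\omega(0)=0$, let $\PP$ be the law of $W$, and put $\theta_t\omega=\omega(t+\cdot)-\omega(t)$. Let $\cF_t$ be generated by the increments before time $t$. Equation \eqref{ns} is solved path by path and defines a continuous cocycle $\phi(t,\omega,x)$ on $H$; see \cite{CF,KS}. We discard $\theta$-invariant null sets without comment.

\begin{lemma}\label{abs}
There are an $\cF_0$-measurable $R\ge1$ and an $\cF_1$-measurable integer $K\ge2$, both with finite moments of all orders, such that the ball $\cD(\omega)=\{|x|^2\le R(\omega)\}$ has the following properties.
\begin{itemize}
\item[(i)] $\phi(1,\omega,\cD(\omega))\subset\cD(\theta_1\omega)$. If $n\in\Z$, $s\le n$ and a solution satisfies $(|u(s)|+1)^2\le e^{n-s}$, then $u(n)\in\cD(\theta_n\omega)$.
\item[(ii)] If $u(-2)\in\cD(\theta_{-2}\omega)$, then $\|u(t)\|_*\le K(\omega)$ for $0\le t\le1$.
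\end{itemize}
\end{lemma}

The proof is in the Appendix. Put $K_n=K(\theta_n\omega)$ and fix an integer $\bar K>\EE K^9$. By the ergodic theorem, almost surely the event
\[
G_m=\Big\{\sum_{-m\le n<0}K_n^9\le\bar Km\Big\}
\]
occurs for all large $m$.

\begin{definition}
A solution has \emph{age $m$} if $u(-m-2)\in\cD(\theta_{-m-2}\omega)$. It is \emph{complete} if it is defined on $\R$ and $\liminf_{t\to-\infty}e^{t/2}|u(t)|=0$. We denote by $\cA_m(\omega)$ and $\cA(\omega)$ the sets of values $u(0)$ of these two kinds of solutions.
\end{definition}

A solution of age $m$ satisfies $\|u\|_*\le K_n$ on $[n,n+1]$ for all $n\ge-m$, and a complete solution has every age. The sets $\cA_m(\omega)$ are compact and decrease to $\cA(\omega)$. This is the random attractor of \cite{CF}, and $\phi(t,\omega,\cA(\omega))=\cA(\theta_t\omega)$.

The difference of two solutions $u,u'$ solves
\begin{equation}\label{lin}
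\partial_tw=\Delta w+\cB(b,w)
\end{equation}
with $b=\frac12(u+u')$. For $u=u'$, equation \eqref{lin} is the linearization of \eqref{ns}. The \emph{frequency} of a nonzero solution is $N(t)=\|w(t)\|_1/|w(t)|$.

\begin{lemma}\label{det}
Let $\|b(t)\|_*\le K(t)$, where $K(t)\ge2$ is piecewise constant, and put $S=\int_s^tK$.
\begin{itemize}
\item[(i)] $\big|\frac{d}{dt}\log|w|+N^2\big|\le K$ and $\frac{d}{dt}\log N\le K^2$. In particular $|w(t)|\le e^S|w(s)|$, and a nonzero solution never vanishes.
\item[(ii)] For constant $K$ and $K^2\tau\le\frac13$,
\[
\tau N(t)^2\le2\log\frac{|w(t-\tau)|}{|w(t)|}+2K\tau,\qquad
N(t)\le\log\frac{|w(t-1)|}{|w(t)|}+2K^2 .
\]
\item[(iii)] The $j$-th singular value of the solution operator of \eqref{lin} from $s$ to $t$ is at most $e^{S-c_0j(t-s)}$, with an absolute constant $c_0>0$.
\item[(iv)] Let $u,u',\tilde u,\tilde u'$ be solutions bounded by $K(\cdot)$ in $\|\cdot\|_*$, with $|u-\tilde u|\le\eps$ and $|u'-\tilde u'|\le\eps$ at time $s$. If $w,\tilde w$ solve \eqref{lin} for the pairs $(u,u')$ and $(\tilde u,\tilde u')$, and $w(s)=\tilde w(s)$, then
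\[
|w(t)-\tilde w(t)|\le Ce^{2S}\eps^{1/2}|w(s)| .
\]
\item[(v)] Let $K$ be a constant integer. Consider a family of functions on $[0,1]$ whose differences solve equations \eqref{lin} with $\|b\|_*\le K$. If it has diameter at most $r$ at time $0$, it splits into at most $e^{CK^4}$ parts of diameter at most $e^{-3K^2}r$ at time $1$.
\end{itemize}
\end{lemma}

These facts are classical in nature, and the proof is in the Appendix.

\section{Random transfer to low modes}\label{s3}

In this section we show that a solution of \eqref{lin} is very unlikely to decay quickly. Let $u,u'$ be solutions of \eqref{ns} with deterministic initial values. Let $w$ solve \eqref{lin} with $b=\frac12(u+u')$ and deterministic $w(0)=w_0\in H^1\setminus\{0\}$. Write $\cG(K,\tau)$ for the event that $\|u\|_*,\|u'\|_*\le K$ on $[0,\tau]$.

\begin{lemma}\label{ball}
Let $p\in\mathbb{N}$ and $A\ge1$. For all $N$ larger than some $N_0(p,A)$, all $w_0$ with $\|w_0\|_1\le N|w_0|$ and all $\eps>0$, we have
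\begin{align}
\PP\big(\cG(N^{1/2},\tau),\ |w(\tau)|\le\eps|w_0|\big)&\le(N^{\alpha+5}\eps)^p&&\text{if }\tau=AN^{-2}\log N,\label{ball1}\\
\PP\big(\cG(N,\tau),\ |P_pw(\tau)|\le\eps|w_0|\big)&\le(N^{C_p}\eps)^p&&\text{if }\tau=N^{-8p-6}.\label{ball2}
\end{align}
\end{lemma}

It is essential that the exponent $\alpha+5$ depends on neither $p$ nor $A$.

\begin{proof}
In Steps 1--3 the constants $c,C$ may depend on $p$. Write $w_0=(w^1,w^2)$. We may assume that $|w_0|=1$ and, exchanging the coordinates if necessary, that $|w^1|^2\ge\frac12$. Fix an integer $1\le v\le N$ and put $\eta=v/N$.

\emph{Step 1: test fields.} For $a\in\R^p$ define
\[
\sigma_a(x_1)=\sum_{i=1}^p\frac{a_i}{iv}\sin(ivx_1),\qquad\zeta_a=(0,\sigma_a),\qquad\psi_a=(-\partial_2,\partial_1)(\sigma_aw^1).
\]
Then $\|\zeta_a\|_*\le C|a|$ and $|\psi_a|\le C\eta^{-1}|a|$. For $y\in H$,
\begin{equation}\label{stress}
\langle\cB(y,w_0),\zeta_a\rangle=\int(y^1w^2+y^2w^1)\,\sigma_a'\,dx .
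\end{equation}
For $y=\psi_a$ the bracket equals $\sigma_a'(w^1)^2+\sigma_a(w^1\partial_1w^1-w^2\partial_2w^1)$. The last term has zero integral in $x_2$ because $\operatorname{div}w_0=0$. Hence
\[
\langle\cB(\psi_a,w_0),\zeta_a\rangle=\int(\sigma_a'w^1)^2dx .
\]
The image of the measure $(w^1)^2dx$ under $x\mapsto vx_1\bmod2\pi$ has mass in $[\frac12,1]$. Its density has total variation at most $C\|w_0\|_1/v$, and so is bounded by $C/\eta$. The function $\sum a_i\cos iy$ has the modulus of a polynomial of degree at most $2p$ in $e^{iy}$. Factoring this polynomial shows that the modulus is at least $ct^{2p}|a|$ outside a set of measure $Ct$. Taking $t=c\eta$ gives
\[
\int(\sigma_a'w^1)^2dx\ge2\mu|a|^2,\qquad\mu=c\eta^{4p}.
\]
Replacing $\psi_a$ by $P_L\psi_a$ changes \eqref{stress} by at most $|\psi_a|L^{-1}|\nabla(\sigma_a'w_0)|\le CN|a|^2/(\eta L)$. With $L=CN/(\eta\mu)$ we therefore have
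\begin{equation}\label{gram}
\langle\cB(P_L\psi_a,w_0),\zeta_a\rangle\ge\mu|a|^2 .
\end{equation}

\emph{Step 2: shifts of the noise.} Let $0<\tau_0\le\min(\tau,N^{-2})$. Fix a smooth $\chi\ge0$ supported in $(0,1)$ with integral one, and put
\[
g(t)=\chi(t/\tau_0)P_L\psi_a,\qquad h_a(t)=g(t)-\int_0^t\Delta g\,ds .
\]
The map $a\mapsto h_a$ is linear, and injective by \eqref{gram}. By \eqref{noise} the Cameron--Martin norm of $h_a$ is at most
\begin{equation}\label{cm}
CL^\alpha\tau_0^{1/2}(\tau_0^{-1}+L^2)\eta^{-1}|a| .
\end{equation}
Put $\cE=e^{p^2v^2\tau}$, and let $K\ge2$ satisfy
\begin{equation}\label{small}
N\sqrt{\tau_0}+\cE K\sqrt\tau\le c\,\eta\mu
\end{equation}
with a sufficiently small $c$. Let $\mathcal H$ be the event $\cG(K,\tau)\cap\{|P_{pv}w(\tau)|\le\eps\}$. We claim that
\begin{equation}\label{claim}
\omega\in\mathcal H\ \text{ and }\ \omega+h_a\in\mathcal H\quad\Longrightarrow\quad|a|\le C\eps\cE/(\tau_0\mu).
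\end{equation}

\emph{Step 3: proof of the claim.} Mark the solutions driven by $\omega+h_a$ with a tilde. Let $|y|_{(r)}$ be the $\ell^r$ norm of the Fourier coefficients of $y$. The $k$-th coefficient of $\cB(y,y')$ is bounded by $2|k|\sum_l|\hat y_l||\hat y'_{k-l}|$, and $|k|e^{-|k|^2t}\le t^{-1/2}$. So the solution of $\partial_t\xi=\Delta\xi+\cB(y,y')$ with $\xi(0)=0$ obeys
\begin{equation}\label{duh}
\int_0^\tau|\xi|_{(r)}dt\le4\sqrt\tau\int_0^\tau|y|_{(r_1)}|y'|_{(r_2)}dt,\qquad1+\tfrac1r=\tfrac1{r_1}+\tfrac1{r_2}.
\end{equation}
Let $I=\int|g|\,dt\le C\tau_0\eta^{-1}|a|$, and note that $K\sqrt\tau\le\frac18$. The function $\rho=\tilde u-u-g$ vanishes at time $0$ and solves
\[
\partial_t\rho=\Delta\rho+\cB\big(\tfrac12(u+\tilde u),g+\rho\big).
\]
Thus \eqref{duh} gives $\int_0^\tau|\rho|\le8K\sqrt\tau I$. The same holds for $u'$, so $\tilde b-b=g+\bar\rho$ with $\int_0^\tau|\bar\rho|\le8K\sqrt\tau I\le I$. Next, $\xi=\tilde w-w$ solves
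\[
\partial_t\xi=\Delta\xi+\cB(\tilde b,\xi)+\cB(g+\bar\rho,w),\qquad\xi(0)=0 .
\]
Since $|w|\le2$, \eqref{duh} gives $\int_0^\tau|\xi|_{(\infty)}\le32\sqrt\tau I$.

We test this equation with $\zeta(t)=e^{-t\Delta}\zeta_a$. We have $\|\zeta(t)\|_*\le C\cE|a|$ and
\[
|\langle\cB(y,y'),\zeta\rangle|\le2\|\zeta\|_*\min\big(|y||y'|,\ |y|_{(1)}|y'|_{(\infty)}\big).
\]
It follows that
\[
\langle\xi(\tau),\zeta(\tau)\rangle\ge\int_0^{\tau_0}\langle\cB(g,w),\zeta\rangle\,dt-C\cE K\sqrt\tau\,I|a| .
\]
For $t\le\tau_0$ we have $\|\zeta(t)-\zeta_a\|_*\le CN^2t|a|$, and $|w(t)-w_0|\le(N+8K)\sqrt t$ by Duhamel's formula. By \eqref{gram} and \eqref{small},
\[
\langle\xi(\tau),\zeta(\tau)\rangle\ge\tau_0\mu|a|^2-C\big(N\sqrt{\tau_0}+\cE K\sqrt\tau\big)I|a|\ge\tfrac12\tau_0\mu|a|^2 .
\]
The left side is at most $C\eps\cE|a|$, because $\zeta(\tau)\in P_{pv}H$. This proves \eqref{claim}.

\emph{Step 4: conclusion.} The noise is the sum of a standard Gaussian vector in the $p$-dimensional Cameron--Martin subspace $\{h_a\}$ and an independent remainder. By \eqref{cm} and \eqref{claim}, each section of $\mathcal H$ along this subspace has diameter at most
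\[
d=C\eps\cE L^\alpha\tau_0^{-1/2}(\tau_0^{-1}+L^2)/(\eta\mu).
\]
Hence $\PP(\mathcal H)\le d^p$.

For \eqref{ball1} take $K=N^{1/2}$, $\tau_0=N^{-3}$ and $v=\lceil N/(4p\sqrt A)\rceil$. For large $N$ we have $\cE\le N^{1/4}$, the numbers $\eta$ and $\mu$ are bounded below, and $L\le CN$, with constants depending on $p$ and $A$. So \eqref{small} holds and $d\le C\eps N^{\alpha+19/4}\le\eps N^{\alpha+5}$.

For \eqref{ball2} take $K=N$, $v=1$ and $\tau_0=\tau$. The two sides of \eqref{small} are of order $N^{-4p-2}$ and $N^{-4p-1}$, and $d\le\eps N^{C_p}$.
\end{proof}

Repeated use of \eqref{ball1} brings the frequency down and yields negative moments of every order.

\begin{theorem}\label{neg}
For each $p\ge1$ there is a constant $C_p$ with the following property. Let $u\ne u'$ be solutions with $\cF_0$-measurable initial values such that $\|u\|_*,\|u'\|_*\le K_n$ on $[n,n+1]$ for all $n\ge0$. Then $w=u-u'$ satisfies, for all $m\in\mathbb{N}$,
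\[
\EE\Big[\Big(\frac{|w(0)|}{|w(m)|}\Big)^p\exp\Big(-C_p\sum_{0\le n<m}K_n^9\Big)\,\Big|\,\cF_0\Big]\le e^{N(0)} .
\]
\end{theorem}

\begin{proof}
Put $X=|w(0)|/|w(1)|$. We first show that, for deterministic initial values and any integer $K\ge2$,
\begin{equation}\label{one}
\EE\big[1_{\cG(K,1)}X^p\big]\le\exp\big(N(0)+C_pK^9\big).
\end{equation}
Let $A=10(\alpha+6)$ and $\tau(N)=AN^{-2}\log N$. Let $N_*=\max(K^4,\bar N)$, where $\bar N$ is large and depends only on $p$ and the equation. Define stopping times by $T_0=0$ and
\[
N_i=\max(N(T_i),N_*),\qquad T_{i+1}=T_i+\tau(N_i),\qquad X_i=|w(T_i)|/|w(T_{i+1})| .
\]
Note that $T_{i+1}$ is known at time $T_i$, and that $K^2\tau(N_i)\le1/(3N_i)$. As long as $\|u\|_*,\|u'\|_*\le K$, Lemma \ref{det}(i) gives
\begin{equation}\label{worst}
N(t)\le N_i+1,\qquad|w(T_i)|/|w(t)|\le N_i^{2A}\qquad(T_i\le t\le T_{i+1}).
\end{equation}
If moreover $X_i\le N_i^{A/10}$, Lemma \ref{det}(ii) gives $N(T_{i+1})^2\le N_i^2/5+2K\le N_i^2/4$.

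Apply \eqref{ball1} at time $T_i$ with an exponent $p'\ge2Ap+1$ in place of $p$. Given $\cF_{T_i}$, the event $\cG(K,T_{i+1})\cap\{X_i>N_i^{A/10}\}$ has probability at most $N_i^{-p'}$. So for $N_i\ge2N_*$,
\[
\EE\big[1_{\cG(K,T_{i+1})}X_i^pe^{N_{i+1}}\mid\cF_{T_i}\big]\le N_i^{Ap/10}e^{N_i/2}+N_i^{-1}e^{N_i+1}\le e^{N_i}.
\]
For $N_i<2N_*$, \eqref{worst} bounds the same expectation by $Ze^{N_i}$, where $Z=e(2N_*)^{2Ap}$. Hence
\[
\mathcal M_i=1_{\cG(K,T_i)}(X_0\cdots X_{i-1})^pe^{N_i}Z^{-\#\{l<i:\ N_l<2N_*\}}
\]
is a nonnegative supermartingale. Stop it at the first $i$ with $T_{i+1}\ge1$. On $\cG(K,1)$ this index is finite, since $N(t)\le e^{K^2}N(0)$, and at most $4N_*^2$ earlier steps have $N_l<2N_*$. By \eqref{worst}, the remaining interval $[T_i,1]$ contributes at most $N_i^{2Ap}\le e^{N_i}$ to $X^p$. Therefore
\[
\EE\big[1_{\cG(K,1)}X^p\big]\le Z^{4N_*^2}e^{N(0)+N_*},
\]
which proves \eqref{one}.

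On $\cG(K,1)$ we have $e^{N(1)}\le e^{2K^2}X$ by Lemma \ref{det}(ii). So \eqref{one} with exponent $p+1$ gives
\[
\EE\big[1_{\cG(K,1)}X^pe^{N(1)}\big]\le\exp\big(N(0)+C_pK^9\big)
\]
with a new $C_p$. For the solutions in the theorem, $\{K_0=K\}\subset\cG(K,1)$. Summing over $K$ and using $\sum_{K\ge2}e^{-K^9}<1$, we get
\[
\EE\big[X^pe^{N(1)}e^{-(C_p+1)K_0^9}\mid\cF_0\big]\le e^{N(0)} .
\]
Iterating this inequality proves the theorem.
\end{proof}

\section{Flatness of the attractor}\label{s4}

We now pass from one pair of solutions to all pairs. The exceptional events below are projections of Borel sets, hence universally measurable. We estimate them by Fubini's theorem with the past of the noise held fixed, so the nets need not be chosen measurably.

\begin{lemma}\label{net}
For each integer $\Gamma\ge1$ there is a $D=D(\Gamma)$ with the following property. For $m\ge1$ and $0\le m'\le m/2$ there is a finite family of solutions of age $m$, chosen from the noise before time $-m'$, such that every solution of age $m$ is within $e^{-\Gamma m}$ of one of them at time $-m'$. On $G_m$ the family has at most $e^{Dm}$ members.
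\end{lemma}

\begin{proof}
At time $-m$ the solutions of age $m$ have diameter at most $2K_{-m}$. Apply Lemma \ref{det}(v) on $[n,n+1]$ for $-m\le n<-m'$, with $K_n+\Gamma$ in place of $K$. Choose one solution from each resulting part.
\end{proof}

The next theorem says that orbits which are close now were already close some time ago.

\begin{theorem}\label{back}
Let $\Gamma\ge1$ be an integer. There is a $\delta\in(0,1/(32\bar K)]$ such that, almost surely, the following holds for all large $m$, with $r=e^{-\Gamma m}$ and $m'=\lfloor\delta m\rfloor$. If $u,u'$ have age $m$, then
\[
|u(0)-u'(0)|\le r\quad\Longrightarrow\quad|u(-m')-u'(-m')|\le r^{5/6}.
\]
\end{theorem}

\begin{proof}
Take the family of Lemma \ref{net} with accuracy $r^2$, and let $D=D(2\Gamma)$. Suppose that $m$ is large, that $G_m\cap G_{m'+1}$ occurs, and that the implication fails for some pair. By Lemma \ref{det}(i), the difference $w$ of an approximating pair from the family satisfies
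\begin{equation}\label{bad}
|w(-m')|\ge\tfrac12r^{5/6},\qquad|w(0)|\le2r .
\end{equation}
By Lemma \ref{det}(ii) on $[-m'-1,-m']$,
\[
e^{N(-m')}\le e^{3K_{-m'-1}^2}/|w(-m')|\le e^{3\bar K(m'+1)}r^{-1}.
\]
Now fix the noise before time $-m'$, and apply Theorem \ref{neg} from that time. By Markov's inequality, a given pair from the family satisfies \eqref{bad} on $G_{m'+1}$ with conditional probability at most
\[
(4r^{1/6})^p\,r^{-1}e^{(C_p+3)\bar K(m'+1)} .
\]
There are at most $e^{2Dm}$ pairs. Choose $p$ with $p/6-1\ge2D+2$, and then $\delta\le1/(32\bar K)$ with $(C_p+3)\bar K\delta\le1$. The probability of failure on $G_m\cap G_{m'+1}$ is then at most $Ce^{-m}$. The Borel--Cantelli lemma completes the proof.
\end{proof}

\begin{theorem}\label{flat}
Let $\Gamma\ge1$ be an integer. There are $j$ and $C$ such that, almost surely, the following holds for all large $m$, with $r=e^{-\Gamma m}$. For every $x\in\cA_m(\omega)$ there is a $j$-dimensional subspace $E\subset H$ with
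\[
\dist(x'-x,E)\le Cr^{19/16}\qquad\text{for all }x'\in\cA_m(\omega),\ |x'-x|\le r .
\]
\end{theorem}

\begin{proof}
Let $u,u'$ have age $m$, with $u(0)=x$ and $u'(0)=x'$. Let $J$ be the solution operator of \eqref{lin} from $-m'$ to $0$ with $b=u$. It does not depend on $x'$. Put $\xi=u'(-m')-u(-m')$, so that $|\xi|\le r^{5/6}$ by Theorem \ref{back}. On $G_{m'+1}$, Lemma \ref{det}(iv) for the pairs $(u,u')$ and $(u,u)$ gives
\begin{equation}\label{linz}
|x'-x-J\xi|\le Ce^{2\bar K(m'+1)}r^{5/4}\le Cr^{19/16}.
\end{equation}
Choose $j$ with $c_0j\delta\ge\Gamma$, and let $E$ be spanned by the first $j$ left singular vectors of $J$. By Lemma \ref{det}(iii), $\dist(J\xi,E)\le r^{1/2}|\xi|\le r^{4/3}$ for large $m$.
\end{proof}

A similar argument, based on \eqref{ball2}, shows that low modes detect both secants and tangent vectors of the attractor.

\begin{lemma}\label{modes}
Let $\Lambda\in\mathbb{N}$ and $\kappa\in(0,1)$. There is an $\ell$ such that, for almost every $\omega$ and some $C(\omega)$, the following holds. Let $u,u'$ be complete solutions, and let $w$ solve \eqref{lin} on $(-\infty,0]$ with $b=\frac12(u+u')$ and $|w(t)|\le e^{\Lambda|t|}$. Then
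\[
|w(t)|\le C(\omega)|P_\ell w(t)|^\kappa\qquad(-1\le t\le0).
\]
\end{lemma}

\begin{proof}
Let $m$ be large and assume $G_m\cap G_{2m}$. On $[-3,0]$ all solutions considered are then bounded in $\|\cdot\|_*$ by $K=(\bar Km)^{1/9}$.

We first construct a net. By Lemma \ref{net}, complete solutions can be approximated at time $-m$ within $e^{-(4\bar K+2\Lambda+6)m}$ by $e^{Cm}$ solutions of age $2m$. Replace $(u,u')$ by an approximating pair $(\tilde u,\tilde u')$, keeping $w(-m)$. By Lemma \ref{det}(iv), this changes $w$ on $[-m,0]$ by at most $Ce^{-3m}$. For each such pair, apply Lemma \ref{det}(v) on the unit intervals of $[-m,-3]$, with $K_n+\Lambda$ in place of $K$, to the solutions of \eqref{lin} with $|w(-m)|\le e^{\Lambda m}$. They split into $e^{Cm}$ parts of diameter $Ce^{-3m}$ at time $-3$.

We thus obtain at most $e^{D_1m}$ triples $(\tilde u,\tilde u',\tilde w)$, chosen from the noise before time $-3$, such that every $w$ in the statement is within $e^{-2m}$ of some $\tilde w$ on $[-3,0]$. The constant $D_1$ depends only on $\Lambda$ and the equation.

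Choose $\ell$ with $(1-\kappa)\ell>D_1+3$, and put $\tau=m^{-8\ell-6}$. Suppose that $|w(t)|\ge e^{-\kappa m}$ and $|P_\ell w(t)|\le e^{-m}$ for some $w$ and some $t\in[-1,0]$. Let $s$ be the last point of the grid $-1+e^{-2m}\Z$ with $s\le t$. Since $|\partial_tP_\ell w|\le C_\ell K|w|$, the corresponding $\tilde w$ satisfies
\[
|\tilde w(s-\tau)|\ge\tfrac12e^{-\kappa m},\qquad|P_\ell\tilde w(s)|\le2e^{-m}.
\]
As $|\tilde w|\le e^{3\Lambda}+1$ on $[-3,0]$, Lemma \ref{det}(ii) shows that its frequency at time $s-\tau$ is at most $CK\sqrt m\le m$.

For a given triple and a given $s$, apply \eqref{ball2} at time $s-\tau$ with $N=m$ and $p=\ell$. All this happens with probability at most $(4m^{C_\ell}e^{-(1-\kappa)m})^\ell$. The sum over the triples, the grid points and $m$ is finite. So, almost surely and for all large $m$, the bound $|P_\ell w(t)|\le e^{-m}$ implies $|w(t)|<e^{-\kappa m}$. Since $|w(t)|\le e^\Lambda$, the lemma follows.
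\end{proof}

\section{Existence of bi-Lipschitz embeddings}\label{s5}

This section is deterministic, and $H$ may be any infinite dimensional Hilbert space. Balls are closed. Let $0<\beta\le1$. We call a compact set $X\subset H$ \emph{$(j,\beta)$-flat} if, for all sufficiently small $r$ and all $x\in X$, there is a $j$-dimensional subspace $E(x,r)$ such that
\[
\dist(y-x,E(x,r))\le r^{1+\beta}\qquad\text{for all }y\in X\cap B(x,r).
\]

\begin{theorem}\label{embed}
There is an $n=n(j,\beta)$ such that every $(j,\beta)$-flat set has a bi-Lipschitz embedding into $\R^n$.
\end{theorem}

\begin{proof}
Constants depend only on $j$, and all radii are small.

For each $r$ choose a maximal $r/10$-separated subset of $X$. If $z$ is one of its points, those of its points lying in $B(z,3r)$ have $r/20$-separated projections onto $E(z,3r)$. So there are at most $121^j$ of them. We can therefore colour the net with $121^j$ colours so that points of equal colour are more than $3r$ apart. Fix a smooth $\chi_0:\R\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $z$ in the net put
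\[
\chi_z(x)=\chi_0(|x-z|/r),\qquad\tilde\chi_z(x)=\chi_0(2|x-z|/r).
\]

\emph{Step 1: construction.} Fix a colour and radii $r_{i+1}=r_i^4$, $i\ge1$. Starting from $F_0=0$, we construct smooth maps $F_i:H\to\R^{3j}$ such that
\begin{equation}\label{ind}
\|D^2F_i\|\le r_i^{-2}\ \text{ on }H,\qquad\|DF_i\|\le1+C\sum_{l\le i}r_l^{\beta/2}\le2\ \text{ on }X .
\end{equation}
Let $r=r_i$ and $\lambda=r^{1+\beta/2}$, and let $z$ be a point of the chosen colour in the net for $r$. Put $T=DF_{i-1}(z)$, and let $\Pi$ be the orthogonal projection onto $E=E(z,r)$. Choose an orthonormal basis $(e_a)$ of $E$ for which the vectors $Te_a$ are orthogonal, and put $s_a=|Te_a|$. Choose orthonormal vectors $n_a,n_a'\in\R^{3j}$, $1\le a\le j$, orthogonal to $TE$. With $y_a=\langle x-z,e_a\rangle$, define
\begin{align*}
\Theta(x)&=\lambda\sum_a(1-s_a^2)_+^{1/2}\Big(n_a\cos\frac{y_a}\lambda+n_a'\sin\frac{y_a}\lambda\Big),\\
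f_z(x)&=-\chi_z(x)\,T(1-\Pi)(x-z)+\tilde\chi_z(x)\,\Theta(x).
\end{align*}
The first term removes the derivative in the directions that $X$ does not use at this scale. The second supplies the missing length in the directions that it does use.

Set $F_i=F_{i-1}+\sum_zf_z$. The supports are disjoint, and
\[
|f_z|\le Cr,\qquad\|Df_z\|\le C,\qquad\|D^2f_z\|\le C/\lambda .
\]
This gives the first bound in \eqref{ind}. On $B(z,r)$ we have $\|DF_{i-1}-T\|\le r^{1/2}$. On $X\cap B(z,r)$, flatness therefore gives
\[
DF_i=T\big(1-\chi_z(1-\Pi)\big)+\tilde\chi_zD\Theta+O\big(r^{1/2}+r^\beta+\lambda/r\big).
\]
Where $\tilde\chi_z=0$, the main term has norm at most $\|T\|$. Elsewhere $\chi_z=1$, and the main term is $T\Pi+\tilde\chi_zD\Theta$. This operator vanishes on $E^\perp$ and maps the $e_a$ to orthogonal vectors of length at most $\max(1,s_a)$. This proves \eqref{ind}. The limit $F=\lim F_i$ satisfies $|F-F_i|\le Cr_{i+1}$.

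\emph{Step 2: upper bound.} Let $x,y\in X$ and $t=|x-y|>0$. Let $i$ be the largest index with $t\le r_i^2$, or $i=0$ if there is none. By \eqref{ind}, $|F_i(x)-F_i(y)|\le3t$. The map $F_{i+1}-F_i$ is $C$-Lipschitz, and $|F-F_{i+1}|\le Cr_{i+1}^4\le Ct$. So $F$ is Lipschitz on $X$.

\emph{Step 3: lower bound.} Let $r=r_i$, and suppose that $x\in B(z,r/10)$ for a net point $z$ of the chosen colour. Suppose also that
\begin{equation}\label{range}
r^{1+3\beta/4}\le t\le r^{1+\beta/2}.
\end{equation}
Both cut-offs equal $1$ at $x$ and $y$, so
\[
F_i(x)-F_i(y)=T\Pi(x-y)+\big(\Theta(x)-\Theta(y)\big)+O(r^{1/2}t).
\]
The two main terms are orthogonal. A circular arc of angle at most $\pi$ has a chord at least $2/\pi$ times its length. So their sum has norm at least $\frac2\pi|\Pi(x-y)|\ge\frac2\pi(t-2r^{1+\beta})$. Since $|F-F_i|\le Cr^4$, we conclude that $|F(x)-F(y)|\ge t/2$.

\emph{Step 4: all scales.} Choose an integer $k$ with $4^{1/k}\le(1+3\beta/4)/(1+\beta/2)$, and a small $r_*$. Run the construction for each colour and each starting radius $r_1=r_*^{4^{l/k}}$, $0\le l<k$. The intervals \eqref{range} then cover $(0,t_0]$, where $t_0=r_*^{1+\beta/2}$. Together these maps give a Lipschitz map on $X$ with the required lower bound for $t\le t_0$.

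For $t>t_0$, take the net for $r=t_0/2$ and assign distinct unit vectors $v_z\in\R^2$ to its finitely many points. For each colour add the Lipschitz map $\sum_z\chi_zv_z$. If $x\in B(z,r/10)$, the map for the colour of $z$ equals $v_z$ at $x$. Its value at $y$ is a nonnegative multiple of some other $v_{z'}$, or zero, and so stays a fixed distance away from $v_z$. Since $X$ is bounded, this proves the theorem with $n=(3jk+2)121^j$.
\end{proof}

\begin{lemma}\label{ext}
Let $X\subset H$ be compact and let $\Phi:X\to\R^n$ be a bi-Lipschitz embedding. Then $\Phi^{-1}$ extends to a bi-Lipschitz embedding of $\R^n$ into $H$.
\end{lemma}

\begin{proof}
Let $Y=\Phi(X)$ and $d(y)=\dist(y,Y)$. Extend $\Phi$ to a Lipschitz map $H\to\R^n$. Let $\Psi_0$ be the Whitney extension of $\Phi^{-1}$ \cite[Ch.~VI]{St}. It is Lipschitz and takes values in the convex hull of $X$. It maps each shell $\{2^{k-2}\le d\le2^{k+2}\}$ into a finite dimensional subspace $H_k$, since the shell meets only finitely many Whitney cubes. The map $e(y)=y-\Phi(\Psi_0(y))$ is Lipschitz and vanishes on $Y$, so $|e|\le Cd$.

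Let $\eps>0$. By compactness of $X$ we can choose successively linear isometries $\iota_k:\R^n\to H$, $k\in\Z$, with mutually orthogonal ranges, such that $\iota_k(\R^n)\perp H_k$ and $|\iota_k^*x|\le\eps2^k$ on $X$. Let $\chi\ge0$ be Lipschitz and supported in $[\frac12,2]$, with $\sum_k\chi(2^{-k}d)^2=1$ for $d>0$. Put
\[
\Psi_1(y)=\sum_k\chi(2^{-k}d(y))\,\iota_ke(y).
\]
This map vanishes on $Y$ and is Lipschitz, because $|e|\le Cd$.

Let $[\,\cdot\,]$ denote the increment between two points $y,y'$. As the weights are nonnegative, $|[\Psi_1]|^2\ge\frac12|[e]|^2$. Also $|y-y'|\le|[e]|+C|[\Psi_0]|$. Hence
\[
|[\Psi_0]|^2+|[\Psi_1]|^2\ge c|y-y'|^2,
\]
with $c$ independent of $\eps$. Let $\bar d=\max(d(y),d(y'))$. If $|y-y'|<\bar d/2$, both points lie in the $k$-th shell for every $k$ that contributes to $[\Psi_1]$, and so $[\Psi_0]\perp[\Psi_1]$. Otherwise
\[
|\langle[\Psi_0],[\Psi_1]\rangle|\le C\eps\bar d^{\,2}\le4C\eps|y-y'|^2 .
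\]
For small $\eps$, the map $\Psi_0+\Psi_1$ is the required extension.
\end{proof}

\section{Random Lipschitz manifolds}\label{s6}

We can now prove the main results. A \emph{Lipschitz manifold of dimension $n$} will mean the image of a bi-Lipschitz embedding of $\R^n$ into $H$.

\begin{theorem}\label{main}
Assume \eqref{noise}, and let $\Gamma>0$. There are an integer $n$ and an $\cF_0$-measurable random set $M(\omega)$ such that, almost surely:
\begin{itemize}
\item[(i)] $M(\omega)$ is a Lipschitz manifold of dimension $n$ and contains $\cA(\omega)$;
\item[(ii)] for every bounded set $U\subset H$ and all $t\ge t_0(\omega,U)$,
\[
\sup_{x\in U}\dist\big(\phi(t,\theta_{-t}\omega,x),M(\omega)\big)\le e^{-\Gamma t}.
\]
\end{itemize}
In particular, $\cA(\omega)$ is bi-Lipschitz equivalent to a subset of $\R^n$ and has Assouad dimension at most $n$.
\end{theorem}

\begin{proof}
Fix an integer $\Gamma_1>2\Gamma$ and put $\rho_m=e^{-\Gamma_1m}$. Let $S_m$ be a maximal $\rho_m$-separated subset of $\{x\in\cA_m:\dist(x,\cA_{m+1})\ge\rho_m\}$. The sets $S_m$ are finite, and
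\[
X=\cA\cup\bigcup_{m\ge1}S_m
\]
is compact. Each point of $\cA_m$ is within $\rho_m$ of $S_m\cup\cA_{m+1}$. Iterating this, we find
\begin{equation}\label{attr}
\sup_{x\in\cA_m}\dist(x,X)\le2\rho_m .
\end{equation}

We check that $X$ is flat. By construction, a point of $S_m$ has distance at least $\rho_m$ from all other points of $X$. Let $x\in X$ and $\rho_{m+1}\le r<\rho_m$. If $X\cap B(x,r)$ is not a single point, then it does not meet $S_1\cup\dots\cup S_m$, and so lies in $\cA_m$. By Theorem \ref{flat} for $\Gamma_1$, it lies within $C\rho_m^{19/16}\le r^{9/8}$ of $x+E$ when $r$ is small. Thus $X$ is almost surely $(j,\frac18)$-flat, with a deterministic $j$.

By Theorem \ref{embed} and Lemma \ref{ext}, $X$ lies on a Lipschitz manifold of dimension $n=n(j,\frac18)$. For large $t$, Lemma \ref{abs}(i) shows that all solutions starting in $U$ at time $-t$ have age $\lfloor t/2\rfloor$. So (ii) follows from \eqref{attr}.

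It remains to make the choice measurable. Consider the pairs $(\omega,\Psi)\in\Omega\times C(\R^n;H)$ such that $\Psi$ is bi-Lipschitz and $\cA_m(\omega)$ lies within $2\rho_m$ of $\Psi(\R^n)$ for all $m\ge1$. These conditions imply (i) and (ii), and they can be tested on countable dense sets. So they define a set that is measurable for the product of $\cF_0$ and the Borel $\sigma$-algebra. Almost all its sections are nonempty. The measurable selection theorem \cite[Theorem III.22]{CV} provides a selector $\Psi_\omega$, which is $\cF_0$-measurable after a change on a null set. Take $M(\omega)=\Psi_\omega(\R^n)$.
\end{proof}

We turn to the description of the attractor as an invariant graph, in the form used in \cite{DLS}. An \emph{invariant measure} is a probability measure on $\Omega\times H$ with marginal $\PP$ that is preserved by the maps $(\omega,x)\mapsto(\theta_t\omega,\phi(t,\omega,x))$. It may depend on the future of the noise.

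\begin{theorem}\label{graph}
Assume \eqref{noise}, and let $\frac12<\kappa<1$. There is an $\ell$ such that the following holds on a $\theta$-invariant set of full measure, with $H^+=P_\ell H$ and $H^-=(H^+)^\perp$.
\begin{itemize}
\item[(i)] There is a $\kappa$-H\"older map $\gamma^*(\omega,\cdot):P_\ell\cA(\omega)\to H^-$ such that
\[
\cA(\omega)=\{x^++\gamma^*(\omega,x^+):x^+\in P_\ell\cA(\omega)\}.
\]
\item[(ii)] The finite dimensional system
\[
dx^+=\big(\Delta x^++P_\ell B(V,V)+P_\ell f\big)\,dt+P_\ell\,dW,\qquad V=x^++\gamma^*(\theta_t\omega,x^+),
\]
has exactly one forward solution with $x^+(t)\in P_\ell\cA(\theta_t\omega)$ for each initial value in $P_\ell\cA(\omega)$. The corresponding $V$ solves \eqref{ns}.
\item[(iii)] For every invariant measure $\mu$ and $\mu$-almost every $(\omega,x)$, we have $x\in\cA(\omega)$ and
\begin{equation}\label{plip}
|x'-x|\le C(\omega,x)\,|P_\ell(x'-x)|\qquad\text{for all }x'\in\cA(\omega).
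\end{equation}
Hence almost every fibre measure of $\mu$ is carried by countably many Lipschitz graphs over $H^+$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\delta$ be given by Theorem \ref{back} for $\Gamma=1$. Let $\ell$ be given by Lemma \ref{modes} for $\Lambda=\lceil1/\delta\rceil+2$.

(i) Differences of complete solutions are bounded by $2K_{\lfloor t\rfloor}\le C(\omega)e^{|t|}$ for $t\le0$. So Lemma \ref{modes} applies to them after division by $C(\omega)$. Using the lemma at $\theta_n\omega$ for all $n\in\Z$, we obtain
\begin{equation}\label{hold}
|x-x'|\le C|P_\ell(x-x')|^\kappa\qquad\text{for }x,x'\in\cA(\theta_t\omega),
\end{equation}
with a random $C$ that is locally bounded in $t\in\R$. This property of $\omega$ is $\theta$-invariant and gives (i).

(ii) Projections of complete solutions solve the system. Conversely, let $x^+$ be a solution on $[0,T]$, and let $u_s$ be the complete solution with $u_s(s)=V(s)$. By \eqref{hold}, the function $y=|P_\ell(V-u_s)|$ satisfies $y(t)\le C\int_s^ty^\kappa$. Hence $y(s+h)\le Ch^{1/(1-\kappa)}$. By \eqref{hold} and Lemma \ref{det}(i),
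\[
|u_{s+h}(t)-u_s(t)|\le Ch^{\kappa/(1-\kappa)}\qquad(s+h\le t\le T).
\]
The exponent exceeds one. Summing over finer and finer partitions of $[0,t]$ gives $V(t)=u_t(t)=u_0(t)$.

(iii) By ergodic decomposition we may assume that $\mu$ is invariant and ergodic for the time one map. In the natural extension, almost every backward orbit returns to some bounded set infinitely often. So $\mu$ is carried by the attractor, on which the time one map is invertible.

Along complete solutions, the time one solution operators of the linearized equation are compact and injective, with norm at most $e^{K}$. We apply the multiplicative ergodic theorem for such cocycles \cite{LL}. Let $J_m$ be the linearized solution operator from $-m$ to $0$ along the orbit of $x$. Let $E$ be the sum of the Oseledets spaces at $(\omega,x)$ with exponents at least $-1/\delta$. The theorem shows that, almost surely, $E$ is finite dimensional and
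\[
\dist(J_m\xi,E)\le C(\omega,x)e^{-m/\delta}|\xi|\qquad(\xi\in H,\ m\in\mathbb{N}).
\]
It also shows that each vector in $E$ extends to a backward solution of the linearized equation growing no faster than a multiple of $e^{\Lambda|t|}$. By Lemma \ref{modes} with $u=u'$, the projection $P_\ell$ is injective on $E$.

Let $x'\in\cA(\omega)$ with $e^{-m-1}<|x'-x|\le e^{-m}$ and $m$ large. Since $e^{-m'/\delta}\le Ce^{-m}$, estimate \eqref{linz} gives
\[
\dist(x'-x,E)\le C(\omega,x)|x'-x|^{19/16}.
\]
This proves \eqref{plip} for $x'$ near $x$, and \eqref{hold} covers the other points. Finally, the set of $x$ for which \eqref{plip} holds with a given constant lies on a Lipschitz graph over $H^+$, by Kirszbraun's theorem.
\end{proof}

\begin{remark}
{\rm The structure of the nonlinearity and the lower bound in \eqref{noise} are used for the transfer to low modes only in Lemma \ref{ball}. The rest of the argument relies on standard parabolic estimates. These alone cannot suffice, in view of \cite{EKZ}. The dimensions $n$ and $\ell$ and the Lipschitz constants depend on the noise, and we have no control of them as it tends to zero. So the theorems do not settle the deterministic problem. We also leave open the case of noise acting on finitely many modes.}
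\end{remark}

\appendix
\section{Proofs of Lemmas \ref{abs} and \ref{det}}

{\bf Proof of Lemma \ref{abs}.}
Let $Y_n$ be one plus the $\frac13$-H\"older seminorm of $\omega:[n,n+1]\to H^4$. These variables are independent and identically distributed, with all moments finite. On $[n,n+1]$ let $\bar\omega$ be the piecewise linear interpolation of $\omega$ with $\lceil CY_n^3\rceil$ equal steps. For large $C$, the function $z=\omega-\bar\omega$ satisfies $\|z\|_4\le1$ and $|\nabla z|_\infty\le\frac14$, and it vanishes at the integers. The function $v=u-z$ solves
\[
\partial_tv=\Delta v+B(u,u)+g,\qquad g=f+\partial_t\bar\omega+\Delta z,\qquad\|g\|_2\le CY_n^3 .
\]
Since $\langle B(u,u),v\rangle=\langle B(u,z),v\rangle$, we get $\frac d{dt}|v|^2+|v|^2\le C_0Y_n^6$. This proves (i) with
\[
R=1+C_0\sum_{n<0}e^{n+1}Y_n^6 .
\]
On the torus $\langle B(u,u),\Delta u\rangle=0$, so $|\langle B(u,u),\Delta v\rangle|=|\langle B(u,u),\Delta z\rangle|\le C|u|\|u\|_1$. Also, by interpolation,
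\[
|\langle B(u,u),v\rangle_{H^3}|\le C|u|_\infty\|u\|_3\|v\|_4\le C\|u\|_1^{7/6}\|u\|_4^{5/6}\|v\|_4 .
\]
Young's inequality gives
\[
\tfrac d{dt}\|v\|_1^2+\|v\|_2^2\le C(|v|^2+Y_n^6),\qquad\tfrac d{dt}\|v\|_3^2+\|v\|_4^2\le C(\|v\|_1^{14}+Y_n^6).
\]
Because $\|v\|_2^2\ge\|v\|_1^4/|v|^2$ and $\|v\|_4^2\ge\|v\|_3^3/\|v\|_1$, both inequalities have superlinear damping. After one unit of time, each yields a polynomial bound that does not depend on the initial value of the norm being estimated. So if $u(-2)\in\cD(\theta_{-2}\omega)$, then $\|v\|_1$ on $[-1,1]$ and $\|v\|_3$ on $[0,1]$ are bounded by a polynomial in $R(\theta_1\omega)$. This proves (ii).\hfill$\square$

\medskip
{\bf Proof of Lemma \ref{det}.}
(i) We have $|\langle\cB(b,w),w\rangle|=|\langle B(w,b),w\rangle|\le K|w|^2$, which is the first estimate. The vector $e=\Delta w+N^2w$ is orthogonal to $w$, and $|\cB(b,w)|\le2K\|w\|_1$. As in \cite{BT},
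\[
\tfrac12|w|^2\tfrac d{dt}N^2=-|e|^2-\langle\cB(b,w),e\rangle\le K^2\|w\|_1^2 .
\]

(ii) By (i), $N^2\ge\frac12N(t)^2$ on $[t-\tau,t]$. Integrating the first estimate in (i) gives the first claim. With $\tau=1/(3K^2)$ and $X=|w(t-1)|/|w(t)|$, it yields $N(t)^2\le6K^2(\log X+K)$. Hence $N(t)\le\log X+K+\frac32K^2$.

(iii) The sum of the first $j$ eigenvalues of $-\Delta$ on $H$ is at least $c_0j^2$. By the trace formula \cite[Ch.~V]{Te}, the solution operator multiplies $j$-dimensional volumes by at most $e^{jS-c_0j^2(t-s)}$.

(iv) By splitting the Fourier series, $|b-\tilde b|_\infty^2\le C|b-\tilde b|\,\|b-\tilde b\|_*\le CKe^S\eps$. The difference $\xi=w-\tilde w$ satisfies
\[
\tfrac d{dt}|\xi|^2\le2K|\xi|^2+2|b-\tilde b|_\infty^2|\tilde w|^2 .
\]
Now use $|\tilde w(t)|\le e^S|w(s)|$ and Gronwall's lemma.

(v) Let $\tau=1/(3K^2)$. By (i) and (ii), the family has diameter at most $2r$ in $H$ and at most $CKr$ in $H^1$ at time $\tau$. So the modes $|k|>C'K$ contribute at most $r/6$ to its diameter. The other modes span a space of dimension at most $CK^2$, in which the family splits into $e^{CK^2}$ parts of diameter $r/6$. Each part then has diameter at most $r/3$ in $H$. Repeat this $3K^2$ times.\hfill$\square$

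\end{document}
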